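# The eta correspondence in all non-defining characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Gurevich–Howe eta correspondence to the finite symplectic, unitary and orthogonal groups over every field $\mathbb F_q$, with coefficients of any characteristic not dividing $q$. We prove that it exhausts the irreducible representations of low rank, comes from an equivalence of categories, and preserves decomposition numbers. As a consequence, for such a group $G$ of Witt index $n$, we parametrize the irreducible cross-characteristic representations of dimension up to $|G|^{1/4-O(1/n)}$ by representations of smaller classical groups.

## 1. Introduction

### Previous results

For $q$ odd and $k<n$, Gurevich and Howe [GH1, Theorem 4.3.3] constructed an injection $\eta$ from the complex irreducible representations of $O_k^\pm(q)$ to those of $Sp_{2n}(q)$ of rank $k$. They conjectured that all representations of rank $k$ arise in this way; see also [GH2].

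For complex coefficients and odd $q$, the subject is now well understood. Montealegre-Mora and Gross [MG] decomposed the oscillator representation in the stable range. Pan [P] described and extended $\eta$ in terms of Lusztig's parameters; see [Au] for a survey. Kriz [Kr] proved the exhaustion conjecture. Corresponding results for complex characters of linear, unitary and orthogonal groups are due to Guralnick, Larsen and Tiep [GLT, LT]. The exhaustion results use Lusztig's classification, and the absence of a known relation between that classification and Howe duality for even $q$ is noted in [LT].

Much less is known for modular representations. The classifications of small cross-characteristic representations are due to:

- Guralnick–Magaard–Saxl–Tiep [GMST], for unitary groups and for symplectic groups with $q$ odd;
- Guralnick–Tiep [GT], for symplectic groups with $q$ even;
- Magaard–Malle [MM], for orthogonal groups, under restrictions on the characteristic.

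These reach roughly the square of the smallest nontrivial dimension, which is $q^{O(n)}$. Imai and Tsushima [IT] constructed a modular correspondence for the pair $(Sp_{2n},O_2^-)$.

### Setting

Let $F=\mathbb F_q$ have characteristic $p$, where $p=2$ is allowed. Let $K$ be an algebraically closed field of characteristic $\ell\ne p$, possibly $0$. All modules are finite-dimensional.

Let $V$ be a space over $E$ as in the table, of dimension $m$ and Witt index $n\ge2$, with nondegenerate pairing $\langle\ ,\ \rangle$. Put $Q=|E|$.

| Case | $E$ | $V$ | $G=G(V)$ | "form" means | $\epsilon$ |
|---|---|---|---|---|---|
| (Sp) | $\mathbb F_q$ | symplectic | $Sp(V)$ | quadratic form | $0$ |
| (U) | $\mathbb F_{q^2}$ | skew-Hermitian | $SU(V)$ | Hermitian form | $1/2$ |
| (O) | $\mathbb F_q$ | quadratic | $\Omega(V)$ | alternating form | $1$ |

Write $I(V)$ for the full isometry group. In case (O), *isotropic* means totally singular, and for $q$ even $\Omega(V)$ is the kernel of the Dickson invariant.

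The *radical* of a form $B$ on a space $X$ is the largest subspace $L$ such that $B$ is pulled back from $X/L$. The *rank* of $B$ is $\dim X/L$, and its *type* is the isometry class of the induced form on $X/L$. Write $(\ ,\ )_B$ for the polar form of $B$ in case (Sp), and for $B$ itself otherwise. Call $B$ *nonsingular* if $(\ ,\ )_B$ is nondegenerate.

For isotropic $X\subset V$, let $Z_X\subset G$ be the group of isometries fixing $X^\perp$ pointwise. It is an abelian $p$-group whose characters $\psi_B$ are indexed by the forms $B$ on $X$ (see §2). The *weights* of a $KG$-module on $X$ are the forms $B$ for which $\psi_B$ occurs in it. The *rank* of the module is the largest rank of a weight. In case (Sp) with $q$ odd, this is the rank of [GH1]. Let $\mathcal C_k$ be the category of $KG$-modules of rank at most $k$.

Call $k\geq 0$ **admissible** if either $k\le n-2$, or $k=n-1$, $q>2$ and $V$ is not orthogonal. In the setting of [GH1], every $k<n$ is admissible.

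Let $\beta$ be a nonsingular form on a space $U$ of admissible dimension $k$, and let $H_\beta$ be its isometry group. Thus $H_\beta$ is $O_k^\pm(q)$, $GU_k(q)$ or $Sp_k(q)$ in the three cases. In §5 we construct an oscillator module $\omega_\beta$ for $K[G\times H_\beta]$. Put
$$\Theta_\beta(\tau)=(\omega_\beta\otimes\tau)^{H_\beta}.$$

### Results

**Theorem 1.** *Let $k$ be admissible, and let $\beta$ run over the isometry classes of nonsingular forms of dimension $k$.*

1. *The functors $\Theta_\beta$ induce an equivalence*
$$\prod_\beta KH_\beta\text{-mod}\ \simeq\ \mathcal C_k/\mathcal C_{k-1}.$$
*For simple $\tau$, the module $\Theta_\beta(\tau)$ has exactly one composition factor $\eta_\beta(\tau)$ of rank $k$, and the others have smaller rank. The resulting map*
$$\eta:\bigsqcup_\beta \operatorname{Irr}_K(H_\beta)\longrightarrow\{\text{simple }KG\text{-modules of rank }k\}$$
*is a bijection.*

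2. *On any maximal isotropic subspace, the weights of $\eta_\beta(\tau)$ of rank $k$ are the forms of type $\beta$. Each has multiplicity $Q^{k(m-2n)/2}\dim\tau$.*

3. *Decomposition numbers are preserved. If $\ell>0$, $\tau\in\operatorname{Irr}_{\mathbb C}(H_\beta)$, $\sigma\in\operatorname{Irr}_K(H_\beta)$, and a bar denotes reduction modulo $\ell$, then*
$$[\,\overline{\eta_\beta(\tau)}:\eta_\beta(\sigma)\,]=[\,\overline\tau:\sigma\,].$$
*All other composition factors of $\overline{\eta_\beta(\tau)}$ have rank less than $k$.*

4. *For every $\tau\in\operatorname{Irr}_K(H_\beta)$,*
$$\prod_{i=0}^{k-1}(1-Q^{i-n})\ \le\ \frac{|H_\beta|\,\dim\eta_\beta(\tau)}{Q^{km/2}\,\dim\tau}\ \le\ \prod_{i=0}^{k-1}(1+Q^{i+\epsilon-n}).$$

**Corollary 2.** *Put*
$$D=\begin{cases}n(n+1)/2&\text{in case (Sp)},\\ \lfloor m^2/4\rfloor&\text{in case (U)},\\ j(m-j-1)/2,\ \text{ where } j=2\lfloor n/2\rfloor,&\text{in case (O)}.\end{cases}$$
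*Every simple $KG$-module of dimension less than $q^D/11$ is $\eta_\beta(\tau)$ for a unique admissible $k$ and a unique pair $(\beta,\tau)$.*

Here $q^D=|G|^{1/4+O(1/n)}$. The exponent in the dimension bound is therefore quadratic in $n$, whereas in [GMST, GT, MM] it is linear.

To my knowledge, apart from the smallest ranks, these results are new for all three families when $\ell>0$. The bijection is also new over $\mathbb C$ for symplectic and orthogonal groups with $q$ even. For complex coefficients and odd $q$, we obtain a proof of the known exhaustion theorem that avoids Deligne–Lusztig theory.

The analysis inside one parabolic subgroup (§3) follows the ideas of Howe [Ho] and Li [Li] over local fields. The main new step is Theorem 7, which controls a corner of a quotient of the group algebra without any semisimplicity assumption.

## 2. Preliminaries

We use standard facts on classical groups, including Witt's theorem; see [Ta]. Fix a nontrivial additive character $\psi$ of $F$, compatibly over $\mathbb C$ and over $K$.

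**The groups $Z_X$.** In cases (Sp) and (U), $Z_X$ is generated by the maps
$$v\mapsto v+c\langle v,w\rangle w\qquad(c\in F,\ w\in X).$$
On such a map, $\psi_B$ takes the value $\psi(cB(w))$ in case (Sp) and $\psi(cB(w,w))$ in case (U). In case (O), $Z_X$ is generated by the maps
$$v\mapsto v+\langle v,w\rangle w'-\langle v,w'\rangle w\qquad(w,w'\in X),$$
on which $\psi_B$ takes the value $\psi(B(w,w'))$. For $W\subset X$, restriction of characters to $Z_W$ corresponds to restriction of forms to $W$.

A *pair* $x=(X,B)$ consists of an isotropic subspace and a form on it. Put
$$e_x=|Z_X|^{-1}\sum_{z\in Z_X}\psi_B(z)^{-1}z.$$
Then $ge_xg^{-1}=e_{gx}$ for $g\in I(V)$, and distinct pairs on the same subspace give orthogonal idempotents. Write $(W,\beta)\le(X,B)$ if $W\subset X$ and $B|_W=\beta$.

**The groups $N_W$.** For isotropic $W$, let $N_W\subset G$ be the group of isometries acting trivially on $W$ and on $W^\perp/W$. The map
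$$\varphi:N_W\to\operatorname{Hom}_E(W^\perp/W,W),\qquad u\mapsto(u-1)|_{W^\perp},$$
is a surjective homomorphism with central kernel $Z_W$. If $\varphi(u)=\langle\cdot,v\rangle w$ and $\varphi(u')=\langle\cdot,v'\rangle w'$, direct multiplication gives
$$\psi_\beta([u,u'])=\psi\big(\operatorname{tr}_{E/F}(\langle v',v\rangle\,(w,w')_\beta)\big).\tag{1}$$

Suppose $a=(W,\beta)$ with $\beta$ nonsingular and $\dim W=k$. Then (1) defines a nondegenerate pairing on $N_W/Z_W$. By the Stone–von Neumann theorem,
$$e_aK[N_W]\cong\operatorname{Mat}_d(K),\qquad d=Q^{k(m-2k)/2}.\tag{2}$$
We call its simple module the *Heisenberg module*. Its character vanishes outside $Z_W$.

**Generation.** Let $\dim W=k$ be admissible, and write $W^\perp=W\oplus V_1$. Then $V_1$ has Witt index $n-k$. Admissibility gives the following standard facts:

- $G(V_1)$ is generated by the groups $Z_{X_1}$ with $X_1\subset V_1$ isotropic;
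- $I(V)=G\cdot I(V_1)$;
- the pointwise stabilizer of $W$ in $G$ is $N_W\rtimes G(V_1)$.

By Witt's theorem, $G$ is therefore transitive on the pairs $(W,\beta)$ with $\dim W=k$ and $\beta$ in a given isometry class. The stabilizer of such a pair induces the full isometry group of $\beta$ on $W$.

Taking $k=0$ shows that $G$ acts trivially on modules of rank $0$. This is Theorem 1 for $k=0$, with $\omega_\beta$ trivial. From now on $k\ge1$.

**Lemma 3.** *Let $W\subset X$ be isotropic, and let $\beta$ be a form on $W$ of rank $k=\dim W$.*

(a) *Every extension of $\beta$ to $X$ has rank at least $k$. Those of rank $k$ are the pullbacks of $\beta$ along projections $X\to W$, and each is determined by its radical. The group $N_W$ permutes them transitively, and $u\in N_W$ fixes one of them if and only if $\varphi(u)$ vanishes on $X$.*

(b) *Suppose $\beta$ is nonsingular, and put $\Delta=Z_X\cap N_W$. Then $B\mapsto\psi_B|_\Delta$ is a bijection from the extensions of rank $k$ to the characters of $\Delta$ extending $\psi_\beta$.*

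*Proof.* (a) The radical of an extension meets $W$ trivially. So the rank is at least $k$, with equality exactly when the radical is a complement to $W$. The rest follows because $u$ acts on $X$ as $1+\varphi(u)$.

(b) We have $\Delta/Z_W\cong\operatorname{Hom}(W^\perp/X^\perp,W)$, so both sets have $Q^{k(\dim X-k)}$ elements. The map is $N_W$-equivariant, and $N_W$ is transitive on the target because (1) is nondegenerate. ∎

## 3. Relations in the low-rank algebra

For $1\le k<n$, put
$$A=KG\big/\big(e_x:\ x\text{ a pair of rank}>k\big).$$
Then $\mathcal C_k$ is the category of $A$-modules. **All identities in §§3–4 are in $A$.**

A *$k$-pair* is a pair of rank $k$. It is *minimal* if its subspace has dimension $k$, and *maximal* if its subspace has dimension $n$. The minimal $k$-pairs below a $k$-pair $(X,B)$ correspond to the complements of $\operatorname{rad}B$ in $X$. If $a=(W,\beta)$ is a minimal $k$-pair and $X\supset W$ is isotropic, then
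$$e_a=\sum_{x\ge a}e_x,\tag{3}$$
where the sum is over the $k$-pairs on $X$.

**Lemma 4.** *In case (Sp) with $q$ even and $k<n$ odd, there is no module of rank $k$.*

*Proof.* Let $x=(X,B)$ be a maximal $k$-pair, with radical $L\neq0$. We show that $e_x=0$.

Choose a minimal $k$-pair $a=(W,\beta)\le x$. Since $k$ is odd, the polar form of $\beta$ has a nonzero radical vector $r$. Choose $y\in W^\perp$ not orthogonal to $L$, and put
$$s(v)=v+\langle v,y\rangle r+\langle v,r\rangle y.$$
Then $s\in Z_{W+Fy}$, and $\psi_C(s)=\psi((r,y)_C)$ for every form $C$ on $W+Fy$. This value is $1$ when $C$ is a pullback of $\beta$ along a projection onto $W$. So (3) gives $se_a=e_a$, and hence $se_x=e_x$.

On the other hand, $s$ preserves $X$ and moves $L$, so $sx\ne x$. Therefore $e_x=e_xse_x=e_xe_{sx}s=0$. ∎

In the situation of Lemma 4 there are also no nonsingular forms of dimension $k$, so Theorem 1 holds. In all other situations, a form of dimension and rank $k$ is nonsingular. We assume this from now on, and we assume that $k$ is admissible.

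**Lemma 5.** *Let $a=(W,\beta)$ be a minimal $k$-pair. Then $e_aK[N_W]$ contains $e_x$ for every $k$-pair $x\ge a$. It also contains $e_ag$ for every $g\in G$ fixing $W$ pointwise.*

*Proof.* Let $x=(X,B)$. By Lemma 3(b), $e_x$ equals in $A$ the idempotent of the character $\psi_B|_\Delta$ of $\Delta\subset N_W$. This proves the first claim.

For $z\in Z_X$, equation (3) now gives
$$e_az=\sum_{x=(X,B)\ge a}\psi_B(z)e_x\in e_aK[N_W].$$
The pointwise stabilizer of $W$ commutes with $e_a$, and it is generated by $N_W$ and the groups $Z_X$ with $X\supset W$. The second claim follows. ∎

**Lemma 6.** *Let $x=(X,B)$ be a maximal $k$-pair with radical $L$. Then $ue_x=e_xu=e_x$ for all $u\in N_L$.*

*Proof.* We may assume $e_x\ne0$. Choose a minimal $k$-pair $a=(W,\beta)\le x$. Write $V=(L\oplus L')\perp V_0$, with $L'$ isotropic and $W\subset V_0$.

There is $h\in G$ that is trivial on $V_0$, preserves $L$ and $L'$, and has no eigenvalue $1$ on $L$. If $\dim L\ge2$, identify $L$ with an extension field of $E$ and multiply by an element $\neq1$ of norm $1$. If $\dim L=1$, then $q>2$ and $V$ is not orthogonal, and we use a scalar in $F\setminus\{0,1\}$.

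We claim that $he_x$ is a scalar multiple of $e_x$. The element $h$ fixes $x$ and fixes $W$ pointwise. By Lemma 5, $he_x$ lies in $e_xK[N_W]e_x$, which is a full matrix algebra by (2) and Lemma 5. This algebra is spanned by the elements $ue_x$ with $u\in N_W$ fixing $x$, that is, with $\varphi(u)|_L=0$. Such a $u$ is a product $u_1u_2$ with $u_1\in Z_X\cap N_W$ and $u_2\in N_W\cap I(V_0)$. The factor $u_1$ acts on $e_x$ by a scalar, and $u_2$ commutes with $h$. So $he_x$ is central in the matrix algebra, which proves the claim.

The group $N_L$ fixes $x$, so it commutes with $e_x$. The subgroup $\{u\in N_L:ue_x=e_x\}$ contains $Z_L$, because $B|_L=0$. By the claim it also contains $[h,u]$ for every $u\in N_L$. On $N_L/Z_L=\operatorname{Hom}(L^\perp/L,L)$, the map $u\mapsto[h,u]$ is composition with the invertible map $(h-1)|_L$. Hence the subgroup is all of $N_L$. ∎

## 4. The spanning theorem

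For minimal $k$-pairs $a,b$, put
$$\mathcal S(a,b)=\operatorname{span}_K\{e_ag:\ g\in G,\ gb=a\}\ \subset\ e_aAe_b.$$
This space is zero if $a$ and $b$ have different types. For $g\in G$ we have
$$\mathcal S(a,b)\mathcal S(b,c)\subset \mathcal S(a,c),\qquad g\,\mathcal S(a,b)=\mathcal S(ga,b),\qquad \mathcal S(a,gb)\,g=\mathcal S(a,b).$$
By Lemma 5, $e_x\in\mathcal S(a,a)$ for every $k$-pair $x\ge a$.

**Theorem 7.** *For all minimal $k$-pairs $a,b$, we have $e_aAe_b=\mathcal S(a,b)$.*

*Proof.* Let $x=(X,B)$ and $y=(Y,C)$ be maximal $k$-pairs. Call $(x,y)$ *good* if $e_xe_y\in\mathcal S(a,b)$ for some minimal $k$-pairs $a\le x$ and $b\le y$.

This condition does not depend on the choice of $a$ and $b$. Indeed, any other minimal $k$-pair below $x$ is $ua$ for some $u\in N_{\operatorname{rad}B}$, and Lemma 6 gives $e_xe_y=ue_xe_y\in\mathcal S(ua,b)$. The same argument applies on the right.

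It suffices to prove that every $(x,y)$ is good. Then (3) gives $e_ae_b\in\mathcal S(a,b)$ for all $a,b$, and so
$$e_age_b=e_ae_{gb}\,g\in\mathcal S(a,b)\qquad(g\in G).$$

We use induction on $n-\dim(X\cap Y)$. If $X=Y$, then either $e_xe_y=0$ or $x=y$, and $(x,y)$ is good. Suppose $X\ne Y$.

**Case 1: one of the two radicals is not contained in $X\cap Y$.** By symmetry, assume it is $\operatorname{rad}B$. Choose a hyperplane $X_0$ of $X$ that contains $X\cap Y$ but not $\operatorname{rad}B$. Then $X_0$ contains a complement $W$ to $\operatorname{rad}B$ in $X$. Put $a=(W,B|_W)$, and choose any minimal $k$-pair $b\le y$.

Since $\dim X_0/(X\cap Y)<\dim Y/(X\cap Y)$, some $v\in Y\setminus X$ is orthogonal to $X_0$. The maximal isotropic subspace $X'=X_0+Ev$ meets $Y$ in a larger subspace than $X$ does. Applying (3) on $X'$ and then the induction hypothesis, we get
$$e_xe_y=e_xe_ae_y=\sum_{x'\ge a}e_x\,(e_{x'}e_y)\in\mathcal S(a,a)\,\mathcal S(a,b)\subset\mathcal S(a,b).$$

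**Case 2: both radicals lie in $X\cap Y$, and they are different.** Put $L=\operatorname{rad}B$. The action on $L^\perp/L$ gives a surjection $Z_Y\to Z_{Y/L}$ with kernel $Z_Y\cap N_L$. The characters trivial on this kernel correspond to the forms pulled back from $Y/L$.

The two radicals have the same dimension, so $L\not\subset\operatorname{rad}C$. Hence $\psi_C(z)\ne1$ for some $z\in Z_Y\cap N_L$. By Lemma 6,
$$e_xe_y=e_xze_y=\psi_C(z)\,e_xe_y.$$
So $e_xe_y=0$.

**Case 3: $\operatorname{rad}B=\operatorname{rad}C=L$.** Write $V=(L\oplus L')\perp V_0$ with $L'$ isotropic, and put
$$W=X\cap V_0,\qquad W'=Y\cap V_0,\qquad J=W\cap W'.$$
Then $X=W\oplus L$, $Y=W'\oplus L$ and $X\cap Y=J\oplus L$. Since $X\ne Y$, we have $J\ne W$. Let $a=(W,\beta)\le x$ and $b\le y$ be the minimal $k$-pairs on $W$ and $W'$.

Let $\theta$ be the class of $e_ae_b$ in $e_aAe_b/\mathcal S(a,b)$. This quotient is a bimodule over $\mathcal S(a,a)$ and $\mathcal S(b,b)$. By (3), $\theta$ is the sum of the classes of the products $e_{x'}e_{y'}$, where $x'\ge a$ and $y'\ge b$ are $k$-pairs on $X$ and $Y$. By Cases 1 and 2, only terms in which $x'$ and $y'$ have the same radical can be nonzero. Since $x'$ is determined by its radical,
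$$\theta e_y=e_x\theta e_y=\text{the class of }e_xe_y.\tag{4}$$
We must show that this class is zero.

A common radical of $x'$ and $y'$ lies in $J\oplus L$. So every $x'$ that contributes to $\theta$ has the form $ux$, where $u\in N_W$ and $\varphi(u)$ has image in $J$.

Choose $0\ne w\in W$ with $(w,J)_\beta=0$, and choose $0\ne l\in L$. Take $z\in N_W$ with $\varphi(z)=\langle\cdot,l\rangle w$. Then $z$ is trivial on $X^\perp$, so $z\in Z_X$. Put $c=\psi_B(z)$. By (1), $e_az$ commutes with each $u$ as above, so $ze_{ux}=c\,e_{ux}$. Therefore
$$z\theta=c\,\theta.$$

Now let $g\in I(V)$ exchange $L$ and $L'$ and act trivially on $V_0$. Conjugation by $g$ is an automorphism of $A$ that fixes $e_a$ and $e_b$ and preserves $\mathcal S(a,b)$. Hence $z'=gzg^{-1}\in N_W$ also satisfies $z'\theta=c\,\theta$.

But $\varphi(z')=\langle\cdot,gl\rangle w$ is nonzero on $L$, so $z'x\ne x$ by Lemma 3(a). Thus $e_xz'e_x=0$. Using (4) twice,
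$$c\,\theta e_y=c\,e_x\theta e_y=e_xz'\theta e_y=e_xz'e_x\,\theta e_y=0.$$
So $(x,y)$ is good. ∎

## 5. The oscillator module

For $q$ odd, the module below is the usual oscillator representation of the dual pair, up to a twist by a linear character. We give a construction that also covers even $q$.

**Proposition 8.** *Let $(U,\beta)$ be nonsingular of admissible dimension $k\geq1$, and put $H=H_\beta$. There is a $K[G\times H]$-module $\omega=\omega_\beta$ that has, for each isotropic $W\subset V$, a decomposition*
$$\omega=\bigoplus_{T\in\operatorname{Hom}(W,U)}\omega_T$$
*with the following properties:*

- $\dim\omega_T=Q^{k(m/2-\dim W)}$;
- *$Z_W$ acts on $\omega_T$ by $\psi_{\beta\circ T}$;*
- *$(g,h)\,\omega_T=\omega_{hTg^{-1}}$ for $(g,h)\in G\times H$.*

*For $\ell>0$, the module and these decompositions are reductions of those in characteristic $0$.*

*Proof.* Work first over $\mathbb C$. Form $\tilde V=V\perp(U\oplus U')$, where $U$ and $U'$ are isotropic and dual to each other. The group $\Gamma=G\times H$ embeds in $I(\tilde V)$. It normalizes $N=N_U\subset I(\tilde V)$ and fixes $\psi_\beta$. Let $\omega$ be the Heisenberg module of $N$ with central character $\psi_\beta$. Its dimension is $Q^{km/2}$.

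Let $X\subset V$ be maximal isotropic, and put $\Delta=Z_{U\oplus X}\cap N$. For $T\in\operatorname{Hom}(X,U)$, let $B_T$ be the pullback of $\beta$ along $\mathrm{id}+T:U\oplus X\to U$. Let $\omega_T$ be the $\psi_{B_T}|_\Delta$-eigenspace in $\omega$. By Lemma 3, $\omega=\bigoplus_T\omega_T$, and $N$ permutes the summands transitively.

*Step 1: $\omega$ extends to $N\rtimes\Gamma$.* By uniqueness of the Heisenberg module, there is a projective representation $P$ of $\Gamma$ on $\omega$ that implements the action of $\Gamma$ on $N$. Let $\alpha\in H^2(\Gamma,\mathbb C^\times)$ be its class.

If a subgroup preserves a subspace of dimension $r$, taking determinants shows that $r$ kills the restriction of $\alpha$ to that subgroup. In particular, $\alpha$ has $p$-power order. To prove $\alpha=0$, it therefore suffices to find a subspace of dimension prime to $p$ that is preserved by a Sylow $p$-subgroup of $\Gamma$.

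In case (Sp), $\omega_0$ is a line. It is preserved by $\operatorname{Stab}_G(X)\times H$, which has index prime to $p$.

In case (O), choose a Lagrangian subspace $\Lambda$ of $(U,\beta)$, and put
$$\Sigma=\{u\in N:(u-1)\tilde V\subset V\oplus\Lambda\}.$$
Then $\varphi(\Sigma)=\operatorname{Hom}(V,\Lambda)$ has order $\dim\omega$. Also $\Sigma\cap Z_U=Z_\Lambda$, on which $\psi_\beta$ is trivial. The character of $\omega$ vanishes outside $Z_U$, so $\omega^\Sigma$ is a line. It is preserved by $G\times\operatorname{Stab}_H(\Lambda)$, which has index prime to $p$.

In case (U), we use a classical argument (compare [Da]). Let $t\in H$ be a scalar of order $q+1$, and normalize $P(t)$ so that $P(t)^{q+1}=1$. Conjugation by $P(\gamma)$ multiplies $P(t)$ by a $(q+1)$-th root of unity that depends multiplicatively on $\gamma$. So every $p$-subgroup of $\Gamma$ preserves the eigenspaces of $P(t)$.

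The space $\operatorname{End}(\omega)$ is the direct sum of the lines $\mathbb C\,\omega(u)$ for $u\in N/Z_U$. Conjugation by $P(t)$ permutes these lines and fixes only the line of the identity. Hence $|\operatorname{tr}P(t)|^2=1$. It follows that $\operatorname{tr}P(t)/p$ is not an algebraic integer, so some eigenspace has dimension prime to $p$.

Fix an extension of $\omega$ to $N\rtimes\Gamma$.

*Step 2: the weights.* Write $X^\perp\cap V=X\oplus V_{\rm an}$. By Clifford theory, the stabilizer of $\omega_0$ in $N$ acts irreducibly on $\omega_0$. This stabilizer is
$$\Delta\cdot\big(N\cap I(V_{\rm an}\oplus U\oplus U')\big),$$
and it commutes with $Z_X$. So $Z_X$ acts on $\omega_0$ by a character $\psi_C$. The form $C$ is invariant under $\operatorname{Stab}_G(X)$, hence under $SL(X)$.

We claim that $C=0$. By admissibility, either $n\ge3$, or $n=2$, $q>2$ and $V$ is not orthogonal.

- In cases (Sp) and (U), the value of $C$ on nonzero vectors is constant. Moreover $C$ vanishes on some nonzero vector, unless it is an anisotropic quadratic plane. Such a plane takes $q-1>1$ values on nonzero vectors, so it is excluded.
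- In case (O), $SL(X)$ is transitive on linearly independent pairs of vectors, and some such pair is $C$-orthogonal.

This proves the claim.

Since $Z_{U\oplus X}=\Delta\times Z_X$, this group acts on $\omega_0$ by $\psi_{B_0}$. Conjugating by $N$, we see that it acts on $\omega_T$ by $\psi_{B_T}$.

For any isotropic $W\subset V$ and $T\in\operatorname{Hom}(W,U)$, define $\omega_T$ as the weight space of $Z_{U\oplus W}$ for the pullback of $\beta$ along $\mathrm{id}+T$. For a maximal isotropic $X\supset W$, it is the sum of the $\omega_{T'}$ over the extensions $T'$ of $T$ to $X$. The three properties follow.

Finally, realize $\omega$ over a number field. If $\ell=0$, extend scalars to $K$. If $\ell>0$, first reduce an $N\rtimes\Gamma$-stable lattice. Each $\omega_T$ is the image of an idempotent of a $p$-subgroup, so the decompositions survive reduction. ∎

## 6. Proof of Theorem 1

Fix an isotropic subspace $W$ of dimension $k$. For each $(U,\beta)$, choose a linear isomorphism $\iota:W\to U$ and put $a_\beta=(W,\beta\circ\iota)$. By Proposition 8, $\omega_\beta$ is an $A$-module.

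For the moment fix $\beta$. Write $a=a_\beta$, $H=H_\beta$, $\omega=\omega_\beta$ and $S=\operatorname{Stab}_G(a)$. We claim that the action on $e_a\omega$ gives an isomorphism
$$e_aAe_a\ \xrightarrow{\ \sim\ }\ \operatorname{End}_H(e_a\omega).\tag{5}$$

By Theorem 7, $e_aAe_a=e_aK[S]$. The pointwise stabilizer of $W$ has index $|H|$ in $S$. So Lemma 5 and (2) give
$$\dim e_aAe_a\le d^2|H|.$$

On the other side, $e_a\omega=\bigoplus_{h\in H}\omega_{h\iota}$, and each summand has dimension $d$. Thus $e_a\omega$ is a free $KH$-module of rank $d$. Restriction to $\omega_\iota$ identifies $\operatorname{End}_H(e_a\omega)$ with $\bigoplus_h\operatorname{Hom}_K(\omega_\iota,\omega_{h\iota})$, which has dimension $d^2|H|$.

By (2), $K[N_W]$ maps onto $\operatorname{End}_K(\omega_\iota)$. For each $h$, some element of $S$ carries $\omega_\iota$ to $\omega_{h\iota}$. So the map (5) is surjective, and the dimension bound makes it bijective.

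**Part 1.** Put $e=\sum_\beta e_{a_\beta}$. Every minimal $k$-pair is $G$-conjugate to some $a_\beta$. So a module $M\in\mathcal C_k$ satisfies $eM=0$ exactly when $M\in\mathcal C_{k-1}$.

We now use the standard theory of idempotent truncation (see [Gr, §6.2]). The exact functor $M\mapsto eM$ induces an equivalence from $\mathcal C_k/\mathcal C_{k-1}$ to $eAe$-mod. It also gives a bijection from the simple modules of rank $k$ to the simple $eAe$-modules.

By Theorem 7, $e_{a_\beta}Ae_{a_{\beta'}}=0$ for $\beta\not\cong\beta'$. So (5) gives
$$eAe\cong\prod_\beta\operatorname{End}_{H_\beta}(e_{a_\beta}\omega_\beta).$$
We have $e\,\Theta_\beta(\tau)=(e_{a_\beta}\omega_\beta\otimes\tau)^{H_\beta}$. Since $e_{a_\beta}\omega_\beta$ is a nonzero free $KH_\beta$-module, this functor is a Morita equivalence between $KH_\beta$ and the factor indexed by $\beta$. Part 1 follows.

**Part 2.** Let $X$ be maximal isotropic, and let $B$ be a form of rank $k$ on $X$. The maps $T:X\to U$ with $\beta\circ T=B$ form a single free $H$-orbit if $B$ has type $\beta$, and there are none otherwise. So $B$ has multiplicity $Q^{k(m-2n)/2}\dim\tau$ or $0$ in $\Theta_\beta(\tau)$, accordingly. Only the composition factor $\eta_\beta(\tau)$ contributes to this multiplicity.

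**Part 3.** Map $S$ onto $H$ by $s\mapsto h_s=\iota s\iota^{-1}$, and let $\rho$ be the representation $s\mapsto(s,h_s)$ of $S$ on $\omega_\iota$. Projection to $\omega_\iota\otimes\tau$ gives an isomorphism of $S$-modules
$$e_a\,\eta_\beta(\tau)\cong(e_a\omega\otimes\tau)^H\cong\rho\otimes\tau.$$
Likewise $e_a\,\eta_\beta(\sigma)\cong\overline\rho\otimes\sigma$. The latter $KS$-modules are simple and pairwise non-isomorphic, by Part 1 and the equality $e_aAe_a=e_aK[S]$.

Reduction modulo $\ell$ preserves weights and commutes with applying $e_a$. So the composition factors of $\overline{\eta_\beta(\tau)}$ have rank at most $k$, and by Part 2 those of rank $k$ have the form $\eta_\beta(\sigma)$. In the Grothendieck group of $KS$ we obtain
$$\sum_\sigma[\,\overline{\eta_\beta(\tau)}:\eta_\beta(\sigma)\,]\,[\overline\rho\otimes\sigma]=[\overline\rho\otimes\overline\tau]=\sum_\sigma[\,\overline\tau:\sigma\,]\,[\overline\rho\otimes\sigma].$$
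Comparing coefficients proves Part 3.

**Part 4.** There are $|H|^{-1}\prod_{i<k}(Q^n-Q^i)$ forms of type $\beta$ on $X$. So Part 2 gives the lower bound.

For the upper bound, each $H$-orbit on $\operatorname{Hom}(X,U)$ contributes at most $Q^{k(m-2n)/2}\dim\tau$ to $\dim\Theta_\beta(\tau)$. Counting orbits by Burnside's lemma gives
$$\dim\eta_\beta(\tau)\le\frac{Q^{km/2}\dim\tau}{|H|}\sum_{h\in H}Q^{-n\operatorname{rank}(1-h)}.$$

We bound the sum using Wall's parametrization [Wa]. On $R=(1-h)U$, define
$$\chi\big((1-h)u,\,v\big)=(u,v)_\beta.$$
This is a well-defined nondegenerate bilinear or sesquilinear pairing, so $(R,\chi)$ determines $h$. In the three cases it satisfies, respectively,
$$\chi(v,v)=\beta(v),\qquad\chi(v,v')+\overline{\chi(v',v)}=\beta(v,v'),\qquad\chi(v,v')-\chi(v',v)=\beta(v,v').$$
For a given $R$ of dimension $r$, there are $Q^{r(r-1)/2+\epsilon r}$ pairings satisfying this condition. By the $q$-binomial theorem,
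$$\sum_{h\in H}Q^{-n\operatorname{rank}(1-h)}\le\sum_{r=0}^k\binom kr_{\!Q}Q^{r(r-1)/2+(\epsilon-n)r}=\prod_{i=0}^{k-1}(1+Q^{i+\epsilon-n}).$$
This completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 2

By Theorem 1, it suffices to show that a module $M$ of inadmissible rank $j$ has dimension at least $q^D/11$. In case (O), ranks are even, so $j=2\lfloor n/2\rfloor$. In the other cases, either $j=n$, or $j=n-1$ and $q=2$.

Let $B$ be a weight of $M$ of rank $j$ on a maximal isotropic subspace $X$. Let $L$ be its radical and $\beta$ its type.

*The multiplicity of $B$ is at least $Q^{j(m-2n)/2}$.* This is trivial in case (Sp), where $m=2n$. Otherwise, write $V=(L\oplus L')\perp V_0$ and $W=X\cap V_0$. The group $N_W\cap I(V_0)$ preserves the weight space, and (2) applied to $V_0$ gives the bound.

*The orbit of $B$.* The $GL(X)$-orbit of $B$ has $|H_\beta|^{-1}\prod_{i<j}(Q^n-Q^i)$ elements, where $H_\beta$ is the isometry group of $\beta$. If $j<n$, then $SL(X)$ is already transitive on it. If $j=n$, the group induced on $X$ by $\operatorname{Stab}_G(X)$ has the following description:

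- in case (Sp), it is $GL(X)$;
- in case (O), it contains all elements of square determinant;
- in case (U), it contains all elements with determinant in $F^\times$, while $H_\beta$ supplies all determinants of norm $1$.

So the $GL(X)$-orbit splits into $s\le2$ orbits of equal size under $\operatorname{Stab}_G(X)$, with $s=1$ if $j<n$ or in case (Sp). Therefore
$$\dim M\ \ge\ \frac{Q^{jm/2}}{s\,|H_\beta|}\prod_{i=0}^{j-1}(1-Q^{i-n}).$$

The order formulas bound $|H_\beta|$ by $3q^{j(j-1)/2}$, $\tfrac32q^{j^2}$ and $q^{j(j+1)/2}$ in the three cases. We also have
$$\prod_{i\ge1}(1-2^{-i})>0.288,\qquad\prod_{i\ge2}(1-2^{-i})>0.577,\qquad\prod_{i\ge1}(1-4^{-i})>0.68.$$
These give the following lower bounds.

| Case | Lower bound for $q^{-D}\dim M$ |
|---|---|
| (Sp), $j=n$ | $0.288/3$ |
| (Sp), $j=n-1$, $q=2$ | $0.577/6$ |
| (U), $j=n$ | $0.68/3$ |
| (U), $j=n-1$, $q=2$ | $0.68/6$ |
| (O) | $0.288/2$ |

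Each entry exceeds $1/11$. ∎

**Remark.** The condition $q>2$ for $k=n-1$ cannot be dropped from Theorem 1, even over $\mathbb C$. Take $G=Sp_6(2)$ and $k=2$.

The quadratic forms of rank $3$ on $\mathbb F_2^3$ form one orbit of size $28$. By Lemma 4, the five irreducible characters of degrees $7,15,21,21,27$ therefore have rank $2$. The weights of the permutation module $\mathbb C[V]$ are products of two linear forms, so its constituent of degree $35$ also has rank $2$. This gives six irreducible characters of rank $2$. But $O_2^+(2)\cong C_2$ and $O_2^-(2)\cong S_3$ have only five irreducible characters in total.
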